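\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Esc}{\mathrm{Esc}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\mk}{\mathsf{M}}
\newcommand{\CM}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newenvironment{sketch}[1]{\begin{proof}[Proof Sketch (Appendix~\ref{#1})]}{\end{proof}}

\title{Compact Liveness for Differential Equations\\ Is Undecidable in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies a basic liveness property of polynomial ordinary differential equations (ODEs): every solution leaves the closed unit ball.
Whenever this property is true, it has a one-step proof with a polynomial differential variant.
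We show that it is nevertheless undecidable in three variables, although it is decidable in two.
Undecidability holds for a single polynomial ODE with one rational parameter, hence at fixed degree, and for instances that have neither equilibria nor periodic solutions in the ball.
It follows that the degree of differential variants has no computable bound.
The main step is an exact realization of reversible Turing machines by polynomial flows in three dimensions.
Its tape operations come from the monodromy of a real family of hyperelliptic integrals, which survives polynomial approximation unchanged.

\smallskip\noindent
\textbf{Keywords:} differential equations, liveness, undecidability, differential variants
\end{abstract}

\section{Introduction}

Hybrid systems combine discrete control with continuous motion governed by ordinary differential equations (ODEs).
Their verification needs two kinds of arguments about an ODE: that its solutions stay in a safe region, and that they eventually reach a goal.
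The first kind rests on invariants.
For polynomial ODEs, invariance of a semialgebraic set is decidable and completely axiomatized in differential dynamic logic (dL)~\cite{PT}.
For the second kind, \emph{liveness}, Tan and Platzer~\cite{TP} derive a family of proof rules by refinement.
Their rules for non-linear ODEs share one core step.
A \emph{differential variant}, i.e., a polynomial that increases along solutions, shows that no solution remains in a compact set.

This paper asks whether that step can be decided, as invariance can.
We take the simplest compact set and consider the \emph{escape problem}: does every solution leave the closed unit ball?
Blow up of solutions and exact contact with the goal play no role here, and every true instance has a variant.
We prove that the problem is undecidable as soon as there are three variables, see Table~\ref{tab}.
Three difficulties stand in the way:
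\textit{i)}~the property concerns all initial states, including those that encode no computation,
\textit{ii)}~three variables leave room for two halves of a tape and a direction of motion, but not for error correction, and
\textit{iii)}~a smooth simulation cannot simply be approximated by a polynomial one, since any error eventually destroys the tape.
The paper makes two contributions:
\begin{itemize}
\item Reversible Turing machines are realized \emph{exactly} by polynomial flows in the unit ball of $\R^3$, with control over \emph{every} solution that stays in the ball (Theorem~\ref{thm:real}).
The tape contents are multivalued first integrals of the flow.
\item There is one polynomial ODE $x'=f(x,a)$ in three variables for which the escape problem is complete for the recursively enumerable (r.e.) sets as the parameter $a$ ranges over $\Q$ (Theorem~\ref{thm:main}).
The dimension is optimal.
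\end{itemize}
The constructions are in the body of the paper, and the longer proofs are in Appendix~\ref{app}.

\begin{table}[h]
\centering
\caption{The escape problem for polynomial ODEs with rational coefficients in $n$ variables.}
\label{tab}
\smallskip
\begin{tabular}{l|l|l}
\hline
 & $n\le 2$ & $n\ge 3$\\ \hline
True instances have a variant & yes (Lemma~\ref{lem:var}) & yes (Lemma~\ref{lem:var})\\
False instances have an equilibrium or cycle & yes (Lemma~\ref{lem:plane}) & no (Theorem~\ref{thm:main})\\
Decision problem & decidable & r.e.-complete at fixed degree\\ \hline
\end{tabular}
\end{table}

\section{Background}

This section fixes the liveness property, recalls how it is proved, and introduces the discrete systems used in the reduction.

\subsection{Liveness and Differential Variants}

Let $f\in\Q[x]^n$ and let $B\subset\R^n$ be the closed unit ball.
The dL formula $\langle x'=f(x)\rangle P$ is true in a state if the solution from that state satisfies $P$ at some time $t\ge0$.
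We study validity, i.e., truth in all states, of
\[
\Esc(f)\;\equiv\;\langle x'=f(x)\rangle\,|x|^2>1 .
\]
It is valid iff no solution is \emph{trapped}, i.e., stays in $B$ for all $t\ge0$.
Write $\dot p=\nabla p\cdot f$.
For compact $S$, Tan and Platzer~\cite{TP} derive the rule
\[
\mathrm{SP}_c\quad
\frac{\Gamma\vdash[x'=f(x)\,\&\,\lnot P]S\qquad S\vdash\dot p>0}{\Gamma\vdash\langle x'=f(x)\rangle P},
\]
whose left premise says that solutions stay in $S$ as long as $P$ has not been reached.
For $\Esc(f)$ and $S=B$, that premise is trivial.
The next lemma is known in various forms~\cite{PR,Su}.

\begin{lemma}[Completeness of variants]\label{lem:var}
$\Esc(f)$ is valid iff some $p\in\Q[x]$ has $\dot p>0$ on $B$.
In particular, validity of $\Esc(f)$ is r.e.
\end{lemma}

\begin{lemma}[Escape in the plane]\label{lem:plane}
For $n\le2$, $\Esc(f)$ is valid iff $f$ has no zero in $B$.
This is decidable.
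\end{lemma}

\subsection{Affine Machines}

For $\lambda>1$ and an \emph{offset} $v\in\R^2$, consider four maps of the plane with coordinates $u=(u_1,u_2)$:
\[
L(u)=(\lambda u_1,u_2/\lambda),\qquad X(u)=u+(1,0),\qquad Y(u)=u+(0,1),\qquad T(u)=u+v .
\]
An \emph{affine machine} is a finite directed graph, connected as an undirected graph, whose edges $j$ are labeled by words in $L,X,Y,T$ and their inverses.
Write $F_j^v$ for the map defined by the label, and $S_R=[-R,R]^2$.
A \emph{run with bound $R$} is a sequence of pairs $(q^i,u^i)$, with $u^i\in S_R$, such that $u^{i+1}=F_j^v(u^i)$ for some edge $j$ from $q^i$ to $q^{i+1}$.
A run is \emph{infinite} if it is indexed by $\N$, and \emph{bi-infinite} if it is indexed by $\mathbb Z$.

The machine is \emph{$R$-reversible} if the rectangles $D_j=S_R\cap(F_j^0)^{-1}(S_R)$ have nonempty interior, the $D_j$ are disjoint for edges with a common source, and the $F_j^0(D_j)$ are disjoint for edges with a common target.

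\section{Machines With a Parameter}\label{sec:mach}

This section builds one affine machine whose offset decides whether it has infinite runs.
It follows Hooper's immortality construction~\cite{Ho} in the reversible form of Kari and Ollinger~\cite{KO}.
What is added is a way to read the input from the offset, together with an analysis for arbitrary real register values.

\subsection{Tape Programs}

Tape symbols are $0,\dots,s$, where $s$ is odd and $0$ is the blank.
Put $\rho=2s+4$ and $R=3\rho$, and let $\lambda\ge10R$.
A tape $(t_i)$ with the head on cell $0$ is stored as
\[
u_1=\sum_{i\ge1}t_i\lambda^{1-i},\qquad u_2=\sum_{i\ge1}t_{-i}\lambda^{1-i}.
\]
Vertices are pairs of a control state and a scanned symbol.
There are three kinds of instructions from a state $q$ to a state $q'$:
\begin{itemize}
\item A \emph{rewrite} of $d$ to $d'$ is an edge $(q,d)\to(q',d')$ labeled by the identity.
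\item A \emph{right move} consists of the edges $(q,d)\to(q',d')$, for all $d,d'$, with the maps $Y^dLX^{-d'}$, i.e., $u\mapsto(\lambda(u_1-d'),\,d+u_2/\lambda)$.
A \emph{left move} is the reverse of a right move.
\item \emph{Raising} or \emph{lowering the flag} consists of the edges $(q,d)\to(q',d)$, for all $d$, labeled $T$ or $T^{-1}$.
\end{itemize}
A program is \emph{reversible} if, in it and in its reverse, each state has either a single outgoing instruction or only outgoing rewrites that read different symbols.
In a run with bound $R$, a right move can read $d'$ only if $|u_1-d'|\le R/\lambda$, and likewise for a left move and $u_2$.
So each connected component of a reversible program is a $2\rho$-reversible affine machine.

The offset \emph{encodes} $m\in\N$ if $|\lambda^mv_1-1|\le1/\lambda$ and $|v_2|\le1$.
Raising the flag then adds $1$ to cell $m+1$.
It also adds real numbers in $[-1,1]$, called \emph{dust}, to cells $m+2$ and $-1$.

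\subsection{Searching by Recursion}

Let $W\subseteq\N$ be r.e.
Take a counter machine that runs forever from zero counters and whose first counter takes exactly the values in $W$ at designated states.
By Morita's version~\cite{Mo} of Bennett's history method~\cite{Be}, two more counters make it deterministic in both time directions, with no instruction entering the initial state.
Split each state into two, joined by an increment of a further counter, the \emph{clock}.
Insert an instruction \textsf{check} at the designated states.
Call the result $\CM$, with counters $c_1,\dots,c_k$ and clock $c_k$.

The counters are stored as the word $o\,0^{c_1}\mk_1\cdots0^{c_k}\mk_k$.
The \emph{marks} $\mk_i$ and the \emph{origin symbols} $o$ are distinct positive even symbols.
Allow, for the moment, an instruction \emph{jump}, which takes the head from a non-blank cell to the next non-blank cell in a given direction.
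Program $\PP$ starts in state $q_0$ on an origin symbol, writes $\mk_1,\dots,\mk_k$ on the next $k$ cells, and walks back.
It then simulates $\CM$, starting and ending each instruction on the origin:
\begin{itemize}
\item To increment $c_i$, jump to $\mk_k$, shift $\mk_k,\dots,\mk_i$ one cell to the right in this order, and jump back.
To decrement $c_i$, run this code in reverse.
\item To test $c_i$, jump to $\mk_{i-1}$ (the origin if $i=1$), read the next cell, and go back in one of two states.
Where two tests of $\CM$ enter the same state, merge them by running this code in reverse.
\item To \textsf{check}, raise the flag, jump right, require the symbol $\mk_1$ or $1$, jump left, and lower the flag.
\end{itemize}
After each jump, $\PP$ verifies that it has found the expected symbol, and it has no instruction otherwise.
Thus \textsf{check} stops the program exactly when $c_1=m$, because it then finds $\mk_1+1$.

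A rewrite by which the start-up or an increment puts a mark on a blank cell is a \emph{claim}.
Program $\PP^\pm$ has states $(q,+)$, which execute $\PP$, and states $(q,-)$, which execute $\PP$ in reverse.
If $q$ is the source of a claim, every non-blank symbol leads from $(q,+)$ to $(q,-)$, leaving the tape unchanged.
So $\PP^\pm$ computes until it runs out of blank cells and then undoes its work.

It remains to implement jumps.
A plain scanning loop would run forever on a blank tape.
Instead, give each jump of $\PP^\pm$, from $p$ to $p'$, two new states $p_1,p_2$, its own origin symbol $o$, and these instructions:
\begin{center}
\begin{tabular}{ll}
$p\to p_1$ and $p_2\to p'$ & on every non-blank symbol, leaving it unchanged,\\
$p_1\to p_2$ & a move in the direction of the jump,\\
$p_2\to(q_0,+)$ & rewriting $0$ to $o$ (a \emph{call}),\\
$(q_0,-)\to p_1$ & rewriting $o$ to $0$ (a \emph{return}).
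\end{tabular}
\end{center}
Every blank cell that a jump crosses therefore hosts a fresh run of $\CM$.
The resulting program is reversible.
Fix an origin symbol $o$, and let $\mathcal M_W$ be the connected component of the vertex $((q_0,+),o)$.

\begin{lemma}[Mortality with a parameter]\label{lem:mach}
Suppose that the offset encodes $m$.
\begin{enumerate}
\item[(a)] $\mathcal M_W$ has no periodic run with bound $3\rho$.
\item[(b)] If $m\in W$, then $\mathcal M_W$ has no bi-infinite run with bound $3\rho$.
\item[(c)] If $m\notin W$, then $\mathcal M_W$ has an infinite run with bound $\rho$.
\end{enumerate}
\end{lemma}

\begin{sketch}{app:mach}
The clock forces every bi-infinite run to cross arbitrarily long blank intervals.
These host arbitrarily long correct runs of $\CM$, which reach a \textsf{check} with $c_1=m$ iff $m\in W$.
\end{sketch}

\section{Tape Operations via Monodromy}\label{sec:mono}

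This section obtains the maps $L,X,Y,T$ from differential equations with rational coefficients.
Let $A$ be a $2\times2$ matrix and $b$ a vector of 1-forms on an open set $Z$.
The system $dU=AU+b$ is \emph{integrable} if it has a local solution $U$ with values in $\R^2$ for every initial condition.
The solutions near a point form an affine plane.
Continuation along a loop in $Z$ acts on that plane by an affine map, the \emph{monodromy} of the loop.

\begin{lemma}[Tape monodromy]\label{lem:mono}
There are an open set $Z\subset\R^7$, a point $p_0\in Z$, and $A,b,b^*$ whose coefficients are rational functions over $\Q$ with no poles on $Z$, such that
\begin{equation}\label{eq:sys}
dU=AU+b+a\,b^*
\end{equation}
is integrable for every $a\in\R$.
Its solutions near $p_0$ can be written $U=U^0+aU^*+u_1e_1+u_2e_2$, with $U^0,U^*,e_1,e_2$ independent of $a$.
In the coordinates $u$, four fixed loops at $p_0$ have monodromy $L,X,Y,T$, with $\lambda=3+2\sqrt2$ and $v=a\gamma$.
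Here $\gamma\in\R^2$ is computable and $\gamma_1\ne0$.
\end{lemma}

The construction uses one point $(\zeta_j,\eta_j)$ on each of three real curves with common parameters $\alpha,\mu,\beta,r$:
\begin{equation}\label{eq:curves}
\begin{aligned}
\eta_1^2&=\alpha+\mu\zeta_1^4-r^4\beta\zeta_1^8,\\
\eta_2^2&=\alpha-\mu\zeta_2^4-r^4\beta\zeta_2^8,\\
\eta_3^2&=\beta-\mu\zeta_3^4-r^4\alpha\zeta_3^8.
\end{aligned}
\end{equation}
These equations are linear in $\alpha,\mu,\beta$, with determinant
\begin{equation}\label{eq:det}
-(\zeta_1^4+\zeta_2^4)(1-r^4\zeta_1^4\zeta_3^4)(1+r^4\zeta_2^4\zeta_3^4).
\end{equation}
So $\alpha,\mu,\beta$ are rational functions of $r$ and the three points, which serve as \emph{free} coordinates on $\R^7$.
This freedom is what later permits polynomial approximation.

\begin{sketch}{app:mono}
The three curves are isomorphic over $\mathbb C$, and their integrals satisfy a common Picard--Fuchs system of rank two.
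The system is regular across $r=0$, and a loop around the origin of the $(r,\mu)$-plane has hyperbolic monodromy.
Moving a point around its oval adds a period.
The first two periods generate translations along each eigendirection separately, and the third supplies the offset.
\end{sketch}

\section{Machines in the Unit Ball}

The ball is simply connected, so any map from it to $\R^7$ that realizes the loops of Lemma~\ref{lem:mono} has to meet the poles of~\eqref{eq:sys}.
Clearing denominators could create equilibria there, and an equilibrium is a trapped solution.
The next lemma removes this obstacle.

\begin{lemma}[Nonsingular form]\label{lem:form}
There are a 2-form $\Omega_a$ on $\R^4$, with coordinates $(z,V)\in\R^2\times\R^2$ and coefficients in $\Q[z,V,a]$, and an open set $O\subset\R^2$ with a point $z_0$, such that for all small $|a|$:
\begin{enumerate}
\item[(a)] $\Omega_a$ is nowhere zero and $\Omega_a\wedge\Omega_a=0$, so its kernel is a field of 2-planes.
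\item[(b)] Over $O$, these planes are tangent to the graphs of the solutions $V(z)$ of an integrable system.
Its solutions have coordinates $u_a(z,V)$, defined for $z$ near $z_0$ and continuous in $(a,z,V)$, in which four fixed loops in $O$ have the monodromy of Lemma~\ref{lem:mono}.
\end{enumerate}
\end{lemma}

Every polynomial map $\Psi\colon\R^3\to\R^4$ now defines a polynomial vector field $f$ by
\begin{equation}\label{eq:f}
\Psi^*\Omega_a=f_1\,dx_2\wedge dx_3+f_2\,dx_3\wedge dx_1+f_3\,dx_1\wedge dx_2 .
\end{equation}
Where $f\ne0$, the map $\Psi$ sends the solutions of $x'=f$ to curves tangent to $\ker\Omega_a$.
A small change of $\Psi$ moves these solutions, but it does not change the monodromy that they undergo.

\begin{theorem}[Exact realization]\label{thm:real}
Let $\lambda$ be a positive integer power of $3+2\sqrt2$, let $\rho>0$, and let $\mathcal M$ be a $2\rho$-reversible affine machine.
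There is $f\in\Q[x_1,x_2,x_3,a]^3$ such that for all small $|a|$, and with offset $v=a\gamma$:
\begin{enumerate}
\item[(a)] $f(\cdot,a)$ has no zero in $B$.
\item[(b)] If $\mathcal M$ has an infinite run with bound $\rho$, then a solution of $x'=f(x,a)$ stays in $\Int B$ for all $t\ge0$.
\item[(c)] If some solution is trapped, then $\mathcal M$ has a bi-infinite run with bound $3\rho$.
If some solution in $B$ is periodic, then $\mathcal M$ has a periodic run with that bound.
\end{enumerate}
\end{theorem}

\begin{sketch}{app:real}
Suspend the machine to a flow on a handlebody, and map that flow into $\R^4$ along the loops given by the edge labels.
Extend the map transversally to $\ker\Omega_0$ by the $h$-principle.
Attach thin 2-handles, which turn the handlebody into a ball and trap nothing.
Finally, approximate the map by a polynomial one.
\end{sketch}

\section{Undecidability of Liveness}

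\begin{theorem}[Escape in three dimensions]\label{thm:main}
There are $f\in\Q[x_1,x_2,x_3,a]^3$ and a computable sequence of rationals $(a_m)$ such that
\[
\{m\in\N\mid \Esc(f(\cdot,a_m))\text{ is valid}\}
\]
is many-one complete for the r.e.\ sets.
None of the ODEs $x'=f(x,a_m)$ has an equilibrium or a periodic solution in $B$.
\end{theorem}

\begin{proof}
Let $W$ be a complete r.e.\ set.
Choose a power $\lambda\ge10R$ of $3+2\sqrt2$, and apply Theorem~\ref{thm:real} to $\mathcal M_W$.
Compute rationals $a_m$ with $|\lambda^m\gamma_1a_m-1|\le1/\lambda$.
They tend to $0$.
So for all $m$ from some $m_0$ on, Theorem~\ref{thm:real} applies to $a_m$, and the offset $a_m\gamma$ encodes $m$.

If $m\in W$, no solution is trapped, by Lemma~\ref{lem:mach}(b) and Theorem~\ref{thm:real}(c).
If $m\notin W$, some solution is trapped, by Lemma~\ref{lem:mach}(c) and Theorem~\ref{thm:real}(b).
Equilibria are excluded by Theorem~\ref{thm:real}(a), and periodic solutions by Lemma~\ref{lem:mach}(a) and Theorem~\ref{thm:real}(c).
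Discarding the first $m_0$ terms preserves completeness.
\end{proof}

\begin{corollary}[Dimension threshold]
Validity of $\Esc(f)$ is decidable for $n\le2$.
There is a degree $d$ such that, for every $n\ge3$, it is r.e.-complete for ODEs of degree at most $d$ in $n$ variables.
\end{corollary}

\begin{proof}
Use Lemmas~\ref{lem:var} and~\ref{lem:plane} and Theorem~\ref{thm:main}.
For $n>3$, add the equations $x_i'=0$ for $i>3$.
\end{proof}

The theorem also limits what any automation of rule $\mathrm{SP}_c$ can guarantee.

\begin{corollary}[No computable bounds]
For the valid instances in Theorem~\ref{thm:main}, no computable function of $m$ bounds the least degree of a differential variant on $B$, or the time needed to leave $B$.
No sound, effectively axiomatized calculus proves that a trapped solution exists in all of the invalid instances.
\end{corollary}

\begin{proof}
The existence of a variant of given degree is decidable in real arithmetic, so a degree bound would decide validity.
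In an invalid instance, some solution stays in $\Int B$.
Hence for every time $\tau$, a solution with a rational initial value stays in $\Int B$ during $[0,\tau]$, and validated numerical integration eventually confirms this.
A time bound would therefore make the invalid instances r.e., and so would a calculus as in the statement.
\end{proof}

\section{Related Work}

\paragraph{Liveness Proof Rules.}
Rule $\mathrm{SP}_c$ and the refinement approach are due to Tan and Platzer~\cite{TP}.
Converse theorems for functions that increase along solutions go back to Sullivan~\cite{Su} and, for eventuality, to Prajna and Rantzer~\cite{PR}.
Platzer and Qian~\cite{PQ1,PQ2} prove dL complete for open and for robust properties on bounded time intervals.
Escape from compact sets is decidable for linear ODEs and polytopes~\cite{DC1}, and for linear maps and semialgebraic sets~\cite{DC2}.

\paragraph{Undecidability for Differential Equations.}
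Polynomial ODEs simulate Turing machines with the help of auxiliary variables~\cite{GCB}, also on a sphere of high dimension~\cite{CMP}.
The three-dimensional simulations of Moore~\cite{Moo} and of Cardona, Miranda, Peralta-Salas and Presas~\cite{CMPP} suspend affine tape maps, as we do, but are not polynomial.
These works concern individual solutions.
Among properties of all solutions, Korda~\cite{Ko} proves Lyapunov stability undecidable in dimension five, and Shevchenko, Liu and Liu~\cite{SLL} prove global asymptotic stability of homogeneous ODEs undecidable in large dimension.
In discrete time, Blondel et al.~\cite{BB} use Hooper's theorem to show that mortality of planar piecewise affine maps is undecidable.

\paragraph{Geometric Tools.}
Inhomogeneous Picard--Fuchs equations for incomplete abelian integrals are classical, see Manin~\cite{Ma}.
Perturbing a developing map while its holonomy stays fixed is a standard device for geometric structures~\cite{Th}.
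The extension theorem for transverse maps is due to Gromov and Phillips~\cite{Gr,Ph,EM}.

\section{Conclusion}

Three variables make it undecidable whether all solutions of a polynomial ODE leave the unit ball, and two do not.
The search for a differential variant is therefore complete, but admits no computable stopping rule.
The proof shows that the family $f$ exists without giving a value for its degree, so low degrees remain open.
It also says nothing about solutions after they have left the ball, and does not settle Arnold's stability problem in dimension three~\cite{Ko}.

\begin{thebibliography}{99}\small
\bibitem{Be} C.~H. Bennett. Logical reversibility of computation. \emph{IBM J. Res. Dev.}, 17:525--532, 1973.
\bibitem{BB} V.~Blondel, O.~Bournez, P.~Koiran, C.~Papadimitriou, and J.~Tsitsiklis. Deciding stability and mortality of piecewise affine dynamical systems. \emph{Theor. Comput. Sci.}, 255:687--696, 2001.
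\bibitem{CMP} R.~Cardona, E.~Miranda, and D.~Peralta-Salas. Turing universality of the incompressible Euler equations and a conjecture of Moore. arXiv:2104.04356, 2021.
\bibitem{CMPP} R.~Cardona, E.~Miranda, D.~Peralta-Salas, and F.~Presas. Constructing Turing complete Euler flows in dimension 3. \emph{Proc. Natl. Acad. Sci. USA}, 118(19), 2021.
\bibitem{DC2} J.~D'Costa, E.~Lefaucheux, E.~Neumann, J.~Ouaknine, and J.~Worrell. On the complexity of the escape problem for linear dynamical systems over compact semialgebraic sets. arXiv:2107.02060, 2021.
\bibitem{DC1} J.~D'Costa, E.~Lefaucheux, J.~Ouaknine, and J.~Worrell. How fast can you escape a compact polytope? arXiv:2001.08200, 2020.
\bibitem{EM} Y.~Eliashberg and N.~Mishachev. \emph{Introduction to the $h$-Principle}. AMS, 2002.
\bibitem{GCB} D.~Gra\c{c}a, M.~Campagnolo, and J.~Buescu. Computability with polynomial differential equations. \emph{Adv. Appl. Math.}, 40:330--349, 2008.
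\bibitem{Gr} M.~Gromov. Stable mappings of foliations into manifolds. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 33:707--734, 1969.
\bibitem{Ho} P.~Hooper. The undecidability of the Turing machine immortality problem. \emph{J. Symb. Log.}, 31:219--234, 1966.
\bibitem{KO} J.~Kari and N.~Ollinger. Periodicity and immortality in reversible computing. In \emph{MFCS}, 2008.
\bibitem{Ko} M.~Korda. Lyapunov stability of polynomial vector fields is undecidable. arXiv:2609.22058, 2026.
\bibitem{Ma} Yu.~Manin. Rational points of algebraic curves over function fields. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 27:1395--1440, 1963.
\bibitem{Moo} C.~Moore. Unpredictability and undecidability in dynamical systems. \emph{Phys. Rev. Lett.}, 64:2354--2357, 1990.
\bibitem{Mo} K.~Morita. Universality of a reversible two-counter machine. \emph{Theor. Comput. Sci.}, 168:303--320, 1996.
\bibitem{Ph} A.~Phillips. Smooth maps transverse to a foliation. \emph{Bull. Amer. Math. Soc.}, 76:792--797, 1970.
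\bibitem{PQ1} A.~Platzer and L.~Qian. Axiomatization of compact initial value problems: Open properties. \emph{J. ACM}, 2025.
\bibitem{PQ2} A.~Platzer and L.~Qian. Differential equation inductive robustness axiomatization. arXiv:2606.18685, 2026.
\bibitem{PT} A.~Platzer and Y.~K. Tan. Differential equation invariance axiomatization. \emph{J. ACM}, 67(1), 2020.
\bibitem{PR} S.~Prajna and A.~Rantzer. Convex programs for temporal verification of nonlinear dynamical systems. \emph{SIAM J. Control Optim.}, 46:999--1021, 2007.
\bibitem{SLL} I.~O. Shevchenko, J.~Liu, and X.~Liu. Global asymptotic stability of homogeneous polynomial vector fields is undecidable. arXiv:2610.12434, 2026.
\bibitem{Su} D.~Sullivan. Cycles for the dynamical study of foliated manifolds and complex manifolds. \emph{Invent. Math.}, 36:225--255, 1976.
\bibitem{TP} Y.~K. Tan and A.~Platzer. An axiomatic approach to liveness for differential equations. In \emph{FM}, 2019. arXiv:1904.07984.
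\bibitem{Th} W.~Thurston. \emph{The Geometry and Topology of Three-Manifolds}. Princeton lecture notes, 1980.
\end{thebibliography}

\appendix
\section{Proofs}\label{app}

\subsection{Proofs of Lemmas~\ref{lem:var} and~\ref{lem:plane}}

If $\dot p>0$ on $B$, then $p$ would be unbounded along a trapped solution, which is impossible.
Conversely, suppose that no solution is trapped.
By compactness, there is $\tau$ such that every solution from $B$ is outside $B$ at some time before $\tau$.
Cut off $f$ outside a neighborhood of $B$ to obtain a complete flow $\varphi_t$.
Let $g$ be smooth, zero on $B$ and positive elsewhere, and put $p(x)=\int_0^\tau(\tau-t)g(\varphi_t(x))\,dt$.
Integration by parts gives $\dot p(x)=\int_0^\tau g(\varphi_t(x))\,dt>0$ on $B$.
Any polynomial over $\Q$ that is sufficiently $C^1$-close to $p$ on $B$ is a variant.
Variants can be enumerated and checked in real arithmetic.

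For Lemma~\ref{lem:plane}, a zero of $f$ in $B$ is a trapped solution.
If $n=2$ and a solution is trapped, the Poincar\'e--Bendixson theorem gives a zero or a periodic solution in $B$.
A periodic solution encloses a zero, and this zero lies in $B$.
The case $n=1$ is immediate. \qed

\subsection{Proof of Lemma~\ref{lem:mach}}\label{app:mach}

The \emph{room} of a call or return with registers $u$ is $\sup\{\ell\in\N\mid\lambda^\ell|u_1|\le R\}$, which may be infinite.
Reversing all instructions gives a program of the same form, with the signs exchanged, the origin symbols renamed, and calls and returns interchanged.
So what is proved about calls forward in time also holds for returns backward in time.

\paragraph{Step 1: Calls behave as intended.}
\emph{In an infinite run with bound $R$, a call with room $\ell$ simulates $\CM$ from zero counters for as long as the word fits into cells $0,\dots,\ell$, and it performs no} \textsf{check} \emph{with $c_1=m$.
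If $\ell$ is finite, the call is followed by a matching return with the same registers, within a number of steps that is bounded in terms of $\ell$.}

We use induction on $\ell$, treating $\ell=\infty$ last.
Let $\bar u$ be the registers at the call, and let $t_j$ be what this call has currently put into cell $j$, including its flag and dust.
When the head is on cell $i-1$, with $1\le i\le\ell$, and no inner call is pending,
\begin{equation}\label{eq:reg}
u_1=\sum_{j\ge i}t_j\lambda^{i-j}+\lambda^{i-1}\bar u_1,\qquad\text{so}\qquad |u_1-t_i|\le 2R/\lambda .
\end{equation}
The head never passes the raised flag, so it never moves onto dust.
Since $3R/\lambda<1$, a right move can only read $t_i$.
Likewise, a left move can only read the symbol that was pushed last.

An inner call on cell $i\ge1$ has a first non-blank cell $j\le\ell$ to its right.
By~\eqref{eq:reg} it has $|u_1|\ge\frac12\lambda^{i+1-j}$, so its room is finite and at most $j-i-1<\ell$.
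By induction it returns with the registers restored.
Hence jumps act as specified and the simulation is faithful.
A \textsf{check} with $c_1=m$ would end the run.

If $\ell$ is finite, the clock forces a claim on cell $\ell+1$ after a bounded number of instructions.
The flag is down at that moment and $|u_1|=\lambda^\ell|\bar u_1|>R/\lambda$, so the symbol read is not blank.
The call changes sign, undoes its instructions, and returns with registers $\bar u$.

\paragraph{Step 2: Rooms cannot be bounded.}
\emph{There is no bi-infinite run with bound $R$ in which all calls and returns have room at most some finite $\ell$.}

Suppose there is one.
By Step 1 and its time reversal, calls and returns are matched in nested pairs of bounded duration, and each pair restores the registers.
Delete the outermost pairs together with everything between them.
What remains is a bi-infinite run in which jumps are plain scanning loops.
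A jump over more than $\ell+1$ blanks would have made a call with room greater than $\ell$.
So all jumps finish, and we obtain an infinite run of $\PP^\pm$ whose jumps cross at most $\ell+1$ blanks.

The sign changes at most once, so it is eventually constant.
Every cycle of $\PP$ increments the clock.
The run thus eventually performs infinitely many increments of $c_k$ and no decrements, or the other way around.
Consider the end of the first complete such operation.
The head has just traversed a word $o\,0^{c_1}\mk_1\cdots0^{c_k}\mk_k$ from right to left.
So $u_1$ has the form~\eqref{eq:reg} for this word, with a remainder $\bar u_1$ whose room covers the word.
From then on the instructions are executed faithfully, as in Step 1.
Hence $c_k$ changes monotonically forever, which contradicts $0\le c_k\le\ell+1$.

\paragraph{Step 3: Parts (a) and (b).}
A periodic run has only finitely many different rooms.
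None is infinite, because by Step 1 a call with infinite room makes inner calls with arbitrarily large finite rooms, and similarly for returns.
So Step 2 gives (a).

If $m\in W$, then $\CM$ reaches a \textsf{check} with $c_1=m$ using only cells $0,\dots,\ell$ for some $\ell$.
By Step 1 and its time reversal, all calls and returns in a bi-infinite run have room less than $\ell$.
So Step 2 gives (b).

\paragraph{Step 4: Part (c).}
Let $m\notin W$.
Run the program from $((q_0,+),o)$ on an otherwise blank tape whose cells hold real numbers, so that flags and dust are added to the cells literally.
Call a cell \emph{clean} if it has no dust.

Consider a call followed by $\ell$ clean blank cells and a clean non-blank cell.
We show by induction on $\ell$ that it stays within cells $0,\dots,\ell+1$, scans only clean cells, and returns with the tape restored.
Its own dust exists only during a \textsf{check}, when the head stays within cells $0,\dots,\min(c_1,m)+1$, which are clean.
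So every inner call satisfies the hypothesis with a smaller $\ell$.
No \textsf{check} stops the program, because $m\notin W$.
This completes the induction.
The same argument shows that the initial activation, which has infinitely many blank cells, runs forever.

Pending calls have distinct origins.
Each cell therefore holds an even symbol, at most one flag, and at most two dust terms, so its absolute value is at most $s+2$.
Thus $|u_1|,|u_2|\le2(s+2)=\rho$.
Since the head only moves onto clean cells, each step is an edge of $\mathcal M_W$. \qed

\subsection{Proof of Lemma~\ref{lem:mono}}\label{app:mono}

\paragraph{Step 1: The Picard--Fuchs system.}
Drop the index on the first curve of~\eqref{eq:curves}, and put $\kappa=-r^4\beta$ and $\Delta=\mu^2-4\alpha\kappa$.
Let $\phi_k=\zeta^{4k}d\zeta/\eta$ and $\psi_k=\zeta^{4k}d\zeta/\eta^3$.
Along the curve,
\[
\phi_k=\alpha\psi_k+\mu\psi_{k+1}+\kappa\psi_{k+2},\qquad
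d(\zeta^{4k+1}/\eta)=(4k+1)\phi_k-2\mu\psi_{k+1}-4\kappa\psi_{k+2}.
\]
Write $\equiv$ for equality modulo $d(\zeta/\eta)$ and $d(\zeta^5/\eta)$.
The cases $k=0,1$ give
\[
2\Delta\psi_1\equiv\mu\phi_0+2\kappa\phi_1,\qquad
2\Delta\psi_2\equiv-2\alpha\phi_0-\mu\phi_1,\qquad
\kappa\psi_3\equiv\tfrac32\phi_1+\alpha\psi_1 .
\]
Let $\delta$ be the differential in the parameters at fixed $\zeta$, so $\delta\phi_k=-\frac12(\psi_k\,d\alpha+\psi_{k+1}\,d\mu+\psi_{k+2}\,d\kappa)$.
Put $g_1=\phi_0$, $g_2=r^3\phi_1$, and
\[
\nu_1=\frac{\mu g_1-2r\beta g_2}{2\Delta}\equiv\psi_1,\qquad
\nu_2=-\frac{2\alpha r^3g_1+\mu g_2}{2\Delta}\equiv r^3\psi_2 .
\]
Substitution yields
\begin{align*}
-2\,\delta g_1&\equiv(g_1-\mu\nu_1+r\beta\nu_2)\frac{d\alpha}{\alpha}+\nu_1\,d\mu-\nu_2(4\beta\,dr+r\,d\beta),\\
-2\,\delta g_2&\equiv r^3\nu_1\,d\alpha+\nu_2\,d\mu+4\alpha r^2\nu_1\,dr+\big(\tfrac32g_2+\alpha r^3\nu_1\big)\frac{d\beta}{\beta}.
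\end{align*}
In the second line, the terms in $g_2\,dr/r$ have canceled.
For $\varpi_1=(g_1,g_2)$ we thus have $\delta\varpi_1\equiv A\varpi_1$, where $A$ is rational over $\Q$ and has no poles where $\alpha\beta\Delta\ne0$.
This includes the points with $r=0$ and $\alpha\beta\mu\ne0$.

\paragraph{Step 2: The other two curves.}
Define
\[
\varpi_2=(1,\,-r^3\zeta_2^4)\frac{d\zeta_2}{\eta_2},\qquad
\varpi_3=\Big(r\zeta_3^2,\,-\frac{\mu\zeta_3^2+3r^4\alpha\zeta_3^6}{\beta}\Big)\frac{d\zeta_3}{\eta_3}.
\]
The substitution $\zeta=\omega\zeta_2$, with $\omega^4=-1$, turns the first curve into the second and $\varpi_1$ into $\omega\varpi_2$.
The substitution $\zeta=1/(r\zeta_3)$, $\eta=i\eta_3/(r^2\zeta_3^4)$ turns the first curve into the third.
It turns $\varpi_1$ into $i(r\zeta_3^2,\zeta_3^{-2})\,d\zeta_3/\eta_3$, and adding $i\,d(0,\eta_3/(\beta\zeta_3))$ gives $i\varpi_3$.
This substitution depends on $r$, which changes $\delta\varpi_1$ only by further multiples of $d(\zeta/\eta)$ and $d(\zeta^5/\eta)$.

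After division by $\omega$ and $i$, we therefore have for $j=1,2,3$
\[
\delta\varpi_j=A\varpi_j+\partial_{\zeta_j}\epsilon_j\,d\zeta_j .
\]
Here $\epsilon_j$ is a vector of 1-forms in the parameters whose coefficients are rational over $\Q$ and odd in $\zeta_j$.
Since $\varpi_j$ is regular at $\zeta_j=0$, so is $\epsilon_j$, and being odd it vanishes there.
Let $E_j$ be the integral of $\varpi_j$ from the point with $\zeta_j=0$, $\eta_j>0$ to $(\zeta_j,\eta_j)$.
It follows that
\begin{equation}\label{eq:inhom}
dE_j=AE_j+b_j,\qquad b_j=\varpi_j+\epsilon_j,
\end{equation}
where $b_j$ is rational over $\Q$.
For $\alpha,\beta>0$ and $r\ne0$, each real curve is a smooth oval.
The period $\Pi_j$ of $\varpi_j$ over this oval solves $d\Pi_j=A\Pi_j$.

\paragraph{Step 3: The linear monodromy.}
Set $\alpha=\beta=1$.
The system is regular on the $(r,\mu)$-plane without the origin.
Orient the first two ovals so that the first components of $\Pi_1,\Pi_2$ are positive.
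These components are exchanged by $\mu\mapsto-\mu$.
As $r\to0$ with $\mu=1$, their ratio tends to
\begin{equation}\label{eq:ratio}
\frac{\int_0^\infty(1+\zeta^4)^{-1/2}\,d\zeta}{\int_0^1(1-\zeta^4)^{-1/2}\,d\zeta}
=\frac{\Gamma(\frac14)\Gamma(\frac34)}{\Gamma(\frac12)^2}=\sqrt2 .
\end{equation}
To justify the limit in the numerator, let $\zeta_+\to\infty$ be the positive root of $1+\zeta^4-r^4\zeta^8$.
The range $\zeta\ge\zeta_+/2$ contributes $O(1/\zeta_+)$, and dominated convergence applies to the rest.
At $\mu=0$ the ratio is $1$.
So $\Pi_1,\Pi_2$ are independent solutions, and hence $dA=A\wedge A$ holds identically.

Let $\sigma$ send a function $U(r,\mu)$ to $\operatorname{diag}(1,-1)\,U(-r,\mu)$.
It fixes $\Pi_1$ and $\Pi_2$ as functions on $r\ne0$, so it sends solutions to solutions.
Near $(r,\mu)=(0,1)$ the second oval stays smooth.
Thus $\Pi_2$ is analytic there, and its second component vanishes at $r=0$.
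Let $\hat\Pi_1$ be the continuation of $\Pi_1$ from $r>0$ across this point.
By~\eqref{eq:ratio}, the solutions $\hat\Pi_1+\sigma\hat\Pi_1$ and $2\sqrt2\,\Pi_2$ agree at $(0,1)$, so they are equal.
On $r<0$ we have $\sigma\hat\Pi_1=\Pi_1$.
Crossing at $(0,1)$ therefore sends $\Pi_1$ to $2\sqrt2\,\Pi_2-\Pi_1$ and fixes $\Pi_2$.
Symmetrically, crossing at $(0,-1)$ sends $\Pi_2$ to $2\sqrt2\,\Pi_1-\Pi_2$ and fixes $\Pi_1$.

Continuation from $(1,0)$ around the unit circle, through $(0,1)$ first, is thus the map $M$ with
\[
M\Pi_1=7\Pi_1-2\sqrt2\,\Pi_2,\qquad M\Pi_2=2\sqrt2\,\Pi_1-\Pi_2 .
\]
Its eigenvalues are $3\pm2\sqrt2$, with eigenvectors $e_{1,2}=(4\pm2\sqrt2)\Pi_1-2\sqrt2\,\Pi_2$.
Note that
\begin{equation}\label{eq:eig}
e_{1,2}=4\Pi_1\pm(M\Pi_2+\Pi_2)+(M\Pi_1-7\Pi_1)
\end{equation}
are \emph{integer} combinations of $\Pi_1,\Pi_2,M\Pi_1,M\Pi_2$.

\paragraph{Step 4: The loops in $\R^7$.}
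Let $p_0$ be given by $\alpha=\beta=r=1$, $\mu=0$, $\zeta_j=\frac12$ and $\eta_j>0$.
The \emph{base loop} takes $(r,\mu)$ around the unit circle, keeping $\alpha=\beta=1$, $\zeta_j=\frac12$ and $\eta_j>0$.
The $j$-th \emph{oval loop} takes the $j$-th point around its oval $\eta^2=1-\zeta^8$, keeping everything else fixed.
On these loops, neither~\eqref{eq:det} nor $\alpha\beta\Delta$ vanishes.

Let $Z$ be a small neighborhood of the loops, and view $A$ and the $b_j$ as rational forms on $\R^7$.
Each $E_j$ continues analytically along the loops, because the path of integration stays on a smooth part of its curve.
By~\eqref{eq:inhom}, $b_j$ is analytic on $Z$.
A rational function that is analytic near a real point has no pole there.

Put $b=b_1+b_2$, $b^*=b_3$, $U^0=E_1+E_2$ and $U^*=E_3$.
The local solutions of~\eqref{eq:sys} are then $U^0+aU^*+u_1e_1+u_2e_2$.
Along the base loop the $E_j$ are single-valued, since $\eta_j>0$ for $0\le\zeta_j\le\frac12$.
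So its monodromy is $L$.
The oval loops give the translations by $\Pi_1$, $\Pi_2$ and $a\Pi_3$.
By~\eqref{eq:eig}, suitable products of the base loop and the first two oval loops have monodromy $X$ and $Y$.

Let $\gamma$ be the coordinates of $\Pi_3$ in the basis $e_1,e_2$.
They are computable from the period integrals at $p_0$.
The first component of $\Pi_3$ is $\oint\zeta^2\,d\zeta/\eta\ne0$, so $\gamma\ne0$.
If $\gamma_1=0$, exchange $e_1,e_2$ and reverse the base loop. \qed

\subsection{Proof of Lemma~\ref{lem:form}}

Let $G\subset\R^2$ be a bouquet of four circles at $z_0$.
Choose a smooth map $\pi\colon\R^2\to\R^7$ that equals $p_0$ near $z_0$ and sends the circles to the four loops of Lemma~\ref{lem:mono}.
Pull back $A,b,b^*$ by $\pi$, keeping their names.
For a map $U_0\colon\R^2\to\R^2$, define $\theta$ and $J$ by
\[
\theta=dU_0-AU_0-b-ab^*,\qquad \theta_1\wedge\theta_2=J\,dz_1\wedge dz_2 .
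\]

We first arrange that $J\ne0$ on $G$ for $a=0$.
Let $u(z)$ be the coordinates of the solution that takes the value $U_0(z)$ at $z$, continued along each circle.
The condition says that $z\mapsto u(z)$ is an immersion along $G$.
Put $u(z)=z-z_0$ near $z_0$.
On each circle this prescribes germs of immersions at the two ends.
Both preserve orientation, because the monodromy does.
Join them by an immersed arc and thicken it to an immersed strip.
This defines $U_0$ near $G$.

Now replace $\pi$ and $U_0$ by polynomial maps over $\Q$ that are $C^1$-close to them near $G$.
This changes neither the monodromy nor the condition on $J$.
Let $h\in\Q[z]$ be a common denominator of the pulled back $A,b,b^*$ that has no zero on $G$.
Then $h\theta$ and $h^2J$ are polynomial in $(z,a)$.
Put $w=h\cdot h^2J$, and let $O$ be a neighborhood of $G$ that $\pi$ maps into $Z$ and on which $w\ne0$ for all small $|a|$.

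Substitute $U=U_0+w^3V$.
Then
\[
\chi:=dU-AU-b-ab^*=\theta+w^2\xi,\qquad\text{where }\ \xi=w\,dV+3V\,dw-wAV
\]
is polynomial.
Define
\[
\Omega_a=\frac{\chi_1\wedge\chi_2}{J}
=dz_1\wedge dz_2+wh^3(\theta_1\wedge\xi_2+\xi_1\wedge\theta_2)+w^3h^3\,\xi_1\wedge\xi_2 .
\]
This form is polynomial and satisfies $\Omega_a\wedge\Omega_a=0$.
Where $w=0$, it equals $dz_1\wedge dz_2$.
Where $w\ne0$, its $dV_1\wedge dV_2$ coefficient is $w^5h^3\ne0$.
This proves (a).
Over $O$, its kernel is given by $\chi=0$, which is the pullback of~\eqref{eq:sys} after an invertible affine change of the unknown.
This proves (b). \qed

\subsection{Proof of Theorem~\ref{thm:real}}\label{app:real}

We use the relative $h$-principle for open, diffeomorphism-invariant relations~\cite[\S7.2]{EM} in the following special case.

\begin{quote}\itshape
Let $\mathcal G$ be a smooth field of 2-planes on $\R^4$, and let $H\subset\R^3$ be a compact submanifold with connected complement.
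Let $\Phi_0$ be a map to $\R^4$ that is defined and transverse to $\mathcal G$ near $H$.
If $d\Phi_0$ extends to a bundle map $T\R^3\to T\R^4$ that is fiberwise transverse to $\mathcal G$, then some map $\Phi\colon\R^3\to\R^4$ is transverse to $\mathcal G$ and equals $\Phi_0$ near $H$.
\end{quote}
For $\mathcal G=\ker\Omega_0$, transversality of $\Phi$ means that $\Phi^*\Omega_0$ is nowhere zero.

\paragraph{Step 1: The suspension.}
Let $D_j$ be the rectangles for the bound $2\rho$.
Take a block $S_{4\rho}\times[0,1]$ for each vertex and a tube $D_j\times[1,2]$ for each edge, all with coordinates $(u,t)$.
Glue the bottom of tube $j$ to the top of its source block by the identity.
Glue its top to the bottom of its target block by $F_j^0$.
By reversibility, the gluing regions are disjoint.
The interior $N$ of the resulting space is the interior of a connected orientable handlebody, and it carries the vector field $\partial_t$.
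Let $\Sigma_q$ be the section $t=\frac12$ of block $q$.

For each edge $j$, choose a loop $\ell_j$ in $O$ at $z_0$, constant near its ends, that has monodromy $F_j^{a\gamma}$ for all small $|a|$.
Such loops are products of the loops in Lemma~\ref{lem:form}.
Define $\Phi_0=(z,V)\colon N\to O\times\R^2$ as follows.
On a block, $z=z_0$, and $V$ is determined by $u_0(z_0,V)=u$.
On tube $j$, $z$ follows $\ell_j$ as $t$ increases, and $V$ is continued as a solution of the system for $a=0$.
The monodromy of $\ell_j$ matches the gluing, so $\Phi_0$ is smooth.
The form $\Phi_0^*\Omega_0$ is nowhere zero, and its kernel is spanned by $\partial_t$.

Let $C\subset N$ be the compact set that consists of the squares $S_{3\rho}\times\{\frac12\}$ in all blocks and of the following segments.
For each edge $j$ and each $u$ with $u,F_j^0(u)\in S_{3\rho/2}$, it contains the $\partial_t$-segment from $(u,\frac12)$ through tube $j$ to the next section.
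By removing collars from $N$, choose compact handlebodies with $C\subset\Int H'$, $H'\subset\Int H$ and $H\subset N$.

\paragraph{Step 2: Extension to $\R^3$.}
Embed a neighborhood of $H$ in $\R^3$ so that $H$ is unknotted.
The bundle $T\R^4/\ker\Omega_0$ is trivial.
So $d\Phi_0$ defines a map from $H$ to the space of surjective $2\times3$ matrices, which is homotopy equivalent to $SO(3)$.
Giving one handle of the embedding a full twist changes the class of this map on that handle by the generator of $\pi_1(SO(3))=\mathbb Z/2$.
We may therefore assume that the map is null-homotopic.
It then extends to $\R^3$, and so $d\Phi_0$ extends to a transverse bundle map.

The $h$-principle gives $\Phi\colon\R^3\to\R^4$.
Let $f_0$ be the nowhere zero vector field that corresponds to $\Phi^*\Omega_0$ as in~\eqref{eq:f}.
On $H$ it is a multiple of $\partial_t$.
Replacing $\Omega_a$ by $-\Omega_a$ if necessary, we may assume that the multiple is positive.

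\paragraph{Step 3: The ball.}
Since $H'$ is unknotted, we can attach disjoint discs to it in $\R^3$ that cancel its handles.
The union $H''$ of $H'$ and these discs has arbitrarily small closed neighborhoods that are smooth balls.
By jet transversality, choose the discs to have only contacts of finite order with the trajectories of $f_0$.
Then no disc contains an arc of a trajectory.

We claim that some such ball $K$ has the following property:
\begin{quote}
$(*)$\quad For every vector field sufficiently $C^0$-close to $f_0$ on $K$, every solution that stays in $K$ for all $t\in\R$ stays in $\Int H$.
\end{quote}
Otherwise there are balls shrinking to $H''$, vector fields tending to $f_0$, and solutions in these balls that are outside $\Int H$ at time $0$.
By the Arzel\`a--Ascoli theorem, a subsequence converges to a solution of $f_0$ that stays in $H''$ and is outside $\Int H$ at time $0$.
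Near time $0$ it avoids $H'$, so it lies in a disc, which is a contradiction.

Apply an orientation-preserving diffeomorphism of $\R^3$ that takes $K$ to $B$.
This transports $f_0$ up to a positive factor, which does not affect $(*)$.
So we may assume that $K=B$.

\paragraph{Step 4: Polynomial approximation.}
Let $\Psi\in\Q[x]^4$ be $C^1$-close to $\Phi$ on a compact neighborhood of $B\cup H$, and define $f$ by~\eqref{eq:f}.
For small $|a|$, the field $f(\cdot,a)$ is $C^0$-close to $f_0$ there.
In particular it has no zero, which is (a).
On $\Sigma_q\cap H$, put $\hat u=u_a\circ\Psi$.
Given $\varepsilon>0$, a close enough approximation and a small enough $|a|$ ensure the following:
\begin{enumerate}
\item Property $(*)$ applies to $f(\cdot,a)$, and $|\hat u-u|<\varepsilon$ on all the sets $\Sigma_q\cap H$.
\item Along solutions in $H$, the coordinate $t$ increases at a rate bounded above and below by positive constants, and $u$ changes by less than $\varepsilon$ in each block and tube.
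\item A solution from the initial point of one of the segments in $C$ passes through the same tube to the next section, staying in $\Int H'$.
\item When a solution in $H$ passes from one section to the next through tube $j$, the path $z\circ\Psi$ is so close to $\ell_j$ that it has the same monodromy.
\end{enumerate}
The image of a solution under $\Psi$ is tangent to $\ker\Omega_a$.
By item 4, each passage through tube $j$ therefore transforms $\hat u$ \emph{exactly} by
\begin{equation}\label{eq:exact}
\hat u\mapsto F_j^{a\gamma}(\hat u).
\end{equation}

For (c), the $\omega$-limit set of a trapped solution contains a solution that stays in $B$ for all $t\in\R$.
By $(*)$ this solution stays in $\Int H\subset N$.
By item 2 it passes through a bi-infinite sequence of sections and tubes.
At each section, $u$ is within $\varepsilon$ of some $D_j\subseteq S_{2\rho}$, so $\hat u\in S_{3\rho}$ if $2\varepsilon<\rho$.
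By~\eqref{eq:exact}, the values of $\hat u$ form a bi-infinite run.
A periodic solution in $B$ gives a periodic run in the same way.

For (b), let $(q^i,u^i)$ be an infinite run with bound $\rho$.
Since $|\hat u-u|<\varepsilon$, Brouwer's fixed point theorem gives a point of $C\cap\Sigma_{q^0}$ with $\hat u=u^0$.
Suppose that the solution from this point has reached $\Sigma_{q^i}$ with $\hat u=u^i$, and let $j$ be the next edge of the run.
Both $u^i$ and $F_j^{a\gamma}(u^i)$ lie in $S_\rho$.
For small $\varepsilon$ and $|a|$, independent of $i$, the coordinate $u$ of the solution then satisfies $u,F_j^0(u)\in S_{3\rho/2}$.
By item 3 and~\eqref{eq:exact}, the solution reaches $\Sigma_{q^{i+1}}$ within $\Int H'$, with $\hat u=u^{i+1}$.
By item 2, the duration of each passage is bounded below.
So the solution stays in $H'\subset\Int B$ for all $t\ge0$. \qed

\end{document}
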